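\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eqfd}{\stackrel{f.d.}{=}}

\begin{document}
\title[Distance sets and operator scaling fields]{Distance Sets and Operator Scaling Fields at the Critical Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact subset of $\R^n$ is {\it $s$-regular} if it supports a measure giving mass comparable to $r^s$ to the balls of radius $r$ centered on it. We prove an endpoint version of Falconer's distance conjecture for such sets. For odd $n$, every $n/2$-regular set has a distance set of positive Lebesgue measure. For even $n$ the same holds if the set is uniformly non-flat. In both cases the dimension may even be slightly smaller than $n/2$. The proof applies to both the radial and the angular part of polar coordinates defined by homogeneous functions. The angular part yields densities for operator scaling random fields of critical index. In particular, a $1$-self-similar process with stationary increments has absolutely continuous marginals outside the event that it is linear.
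\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. A compact set $A\subset\R^n$ with more than one point is {\it $(s,C_0)$-regular} if it is the support of a measure $\mu$ such that
\begin{equation}\label{reg}
C_0^{-1}r^s\le\mu(B(x,r))\le C_0r^s\quad\text{for $x\in A$ and $0<r\le\diam A$.}
\end{equation}
Self-similar sets with the open set condition are the standard examples. The {\it distance set} of $A$ is $\Delta(A)=\{|y-x|:x,y\in A\}$.

Falconer's conjecture \cite{Fal} asserts that $\Delta(A)$ has positive Lebesgue measure for every compact $A$ of Hausdorff dimension greater than $n/2$. After partial results, including \cite{GIOW} and Liu's theorem \cite{Liu} for regular planar sets, it has recently been proved. See \cite{BIY,ILL} and the references there. At dimension exactly $n/2$ the conclusion fails for general sets, because of lattice examples. For regular sets the endpoint is known in terms of dimension. Orponen showed that $\Delta(A)$ has Hausdorff dimension one for self-similar planar sets of positive length \cite{Or1}, and packing dimension one for $1$-regular planar sets \cite{Or2}. Shmerkin and Wang \cite{SW} obtained Hausdorff dimension one for all $n/2$-regular sets in $\R^n$. These results leave open whether the distance set has positive measure.

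A question of the same kind arises in probability. Following Bierm\'e, Meerschaert and Scheffler \cite{BMS}, consider a real valued field on $\R^d$ which is {\it operator scaling} and has {\it stationary increments}:
\begin{equation}\label{os}
\{X(c^Ex)\}\eqfd\{c^HX(x)\},\qquad\{X(x+h)-X(h)\}\eqfd\{X(x)\}
\end{equation}
for all $c>0$ and $h\in\R^d$. Here $H>0$ and the eigenvalues of $E$ have positive real parts. For $d=1$ and $E=1$, O'Brien and Vervaat \cite{OV} proved that $X(1)$ has no atoms except in trivial cases, and Davydov \cite{Dav} obtained a density for locally constant processes. We call the field {\it critical} if $H$ is the largest real part of an eigenvalue of $E$. For processes this means $H=1$, as for the Cauchy process. Unless such a process is linear, its paths have nowhere bounded variation \cite{Ver}, and the results just quoted do not exclude a singular continuous marginal law.

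Our aim is to treat both questions by one argument. We show that an $(s,C_0)$-regular set has a distance set of positive measure whenever $n/2-\eta<s\le n/2$. For odd $n$ there is no further hypothesis, and $\eta>0$ depends only on $n$ and $C_0$. For even $n$ we assume that the set is uniformly far from planes of dimension $n/2$, and $\eta$ also depends on the constant in that assumption. In every dimension this settles the case of self-similar sets of dimension $n/2$ with positive Hausdorff measure. We also show that a critical field has a density at almost every $x$, outside the event that it is linear in the critical directions. No moment or distributional assumption is made.

Both questions can be stated in the coordinates of \cite{BMS}. There the Euclidean norm is replaced by a homogeneous function, and computations are done in the polar coordinates $z=\tau(z)^El(z)$. We apply these coordinates to the difference of two points of a set. For $E=I$ its radial part is a distance. If the set is the graph of a field satisfying \eqref{os}, its angular part carries the marginal laws of the field. After linearization, both parts become projections of a convolution of two small pieces of the set. Since convolution raises the dimension, the problem is no longer critical.

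Several ingredients come from earlier work. Multiscale linearization was developed in \cite{HS,KS,SW}, and the removal of bad directions in $L^1$ in \cite{GIOW,Liu}. We quote the radial projection theorem of \cite{OSW,Ren}. Gains in the additive energy of regular sets go back to \cite{DZ,CT}; see also \cite{Kh}. We prove the uniform version that we need. The use of ergodic theorems along magnifications follows \cite{Ho}. A different criterion for absolute continuity, above the critical dimension, is given in \cite{ARW}.

Section 2 contains a criterion for the absolute continuity of radial and angular parts. We verify it for regular sets in section 3 and for the graphs of critical fields in section 4.

\section{Homogeneous functions}

We write $|\cdot|$ for the Euclidean norm and $\lambda^n$ for Lebesgue measure. Balls are closed, and a $k$-plane is an affine subspace of dimension $k$. If $\mu(Q)>0$, then $\mu_Q$ is the normalized restriction of $\mu$ to $Q$. The constant $C$ may change from line to line.

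Let $E$ be a real $n\times n$ matrix whose eigenvalues have real parts $0<a_1<\dots<a_p$. A function $\varphi$ is {\it $E$-homogeneous} if $\varphi(c^Ez)=c\varphi(z)$ for $c>0$. Put $\|z\|_0^2=\int_0^1|t^Ez|^2\,dt/t$ and let $S_0$ be the ellipsoid $\{\|z\|_0=1\}$. For $z\ne0$ the function $r\mapsto\|r^Ez\|_0^2=\int_0^r|t^Ez|^2\,dt/t$ increases from $0$ to $\infty$ with positive derivative. Hence $(r,\theta)\mapsto r^E\theta$ is a diffeomorphism of $(0,\infty)\times S_0$ onto $\R^n\setminus\{0\}$. Denote its inverse by $(\tau,l)$ and set $\tau(0)=0$. The function $\tau$ is even and $E$-homogeneous. By Lemmas 2.1 and 2.2 of \cite{BMS},
\begin{equation}\label{quasi}
\tau(y+z)\le C(\tau(y)+\tau(z)),
\end{equation}
and for every small $\eps>0$,
\begin{equation}\label{growth}
C_\eps^{-1}|z|^{1/a_1+\eps}\le\tau(z)\le C_\eps|z|^{1/a_p-\eps}\quad\text{if }\tau(z)\le1.
\end{equation}
The choice of $S_0$ is immaterial here, since any two continuous $E$-homogeneous functions which are positive off the origin are comparable.

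\begin{defi}\label{radang}
Let $U\subset\R^n\setminus\{0\}$ be open and let $\Phi:U\to\R^m$ be a $C^2$ submersion. Let $T$ be a bi-Lipschitz bijection of $\R^n$ with $T(cz)=cT(z)$ for $c>0$. We call $\Phi$ {\it radial} if $m=1$ and, for some such $T$, the gradient $\nabla\Phi(z)$ is parallel to $T(z)$ throughout $U$. We call $\Phi$ {\it angular} if $m=n-1$ and, for some such $T$, we have $D\Phi(z)T(z)=0$ throughout $U$.
\end{defi}

\begin{remark}\label{ex}
Call $\varphi$ a {\it curved gauge} if it is $I$-homogeneous, positive and $C^2$ off the origin, and the Hessian of $\varphi^2$ is positive definite there. The Euclidean norm is an example. A curved gauge is radial, with $T=\nabla(\varphi^2)$, because the Hessian of $\varphi^2$ lies between two positive multiples of the identity. Its restriction to a subspace is again a curved gauge.

A submersion into $\R^{n-1}$ which is constant along the orbits $r\mapsto r^Ez$ is angular, with $T=E$. This applies to $l$, read in any chart of $S_0$.
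\end{remark}

For a finite measure $\mu$ with compact support, let $M_\mu(\ell)$ be the least number of balls of radius $\ell$ covering $\supp\mu$. Put
\[
\mathcal E_\mu(\ell,\delta)=\sup_B\mu^{\otimes4}\{(z_1,\dots,z_4)\in B^4:|z_1+z_2-z_3-z_4|\le\delta\},
\]
where $B$ ranges over the balls of radius $\ell$.

\begin{defi}
The measure $\mu$ is {\it $\gamma$-spread} if
\[
M_\mu(r^2)^4\,\mathcal E_\mu(r^2,r^3)=O(r^\gamma)\quad\text{as }r\to0.
\]
\end{defi}

\begin{lemma}\label{planes}
Every restriction of a $\gamma$-spread measure is $\gamma$-spread. A $\gamma$-spread measure vanishes on all $k$-planes with $k<\gamma$.
\end{lemma}

\begin{proof}
The first assertion is clear. For the second we may therefore assume that $\mu\ne0$ is carried by a $k$-plane. Some ball $B$ of radius $\ell$ has mass at least $\mu(\R^n)/M_\mu(\ell)$. The sums of two points of $B\cap\supp\mu$ fall into $O((\ell/\delta)^k)$ sets of diameter $\delta$. By the Cauchy--Schwarz inequality, $\mathcal E_\mu(\ell,\delta)\ge C^{-1}(\delta/\ell)^k\mu(B)^4$. Thus $\gamma\le k$.
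\end{proof}

An {\it $r$-tube} is the $r$-neighborhood of a line. The next result is due to Orponen, Shmerkin and Wang \cite{OSW} in the plane and to Ren \cite[Theorem 1.13]{Ren} in general.

\begin{theorem}\label{tubes}
Let $1\le k\le n-1$ and $k-1<\sigma<s\le k$. Let $\mu,\nu$ be finite measures with disjoint compact supports, which give mass at most $Cr^s$ to every ball of radius $r$ and vanish on all $k$-planes. For every $\eps>0$ there are a constant $K$ and a Borel set $G\subset\R^n\times\R^n$, with $(\mu\otimes\nu)(G^c)<\eps$, such that
\[
\nu\{y\in R:(x,y)\in G\}\le Kr^\sigma
\]
for all $x\in\supp\mu$, all $r>0$ and all $r$-tubes $R$ containing $x$.
\end{theorem}

The statement in \cite{Ren} allows mass on $k$-planes. It discards in addition the pairs lying in an $r_0$-neighborhood of a $k$-plane whose mass exceeds a prescribed threshold, where $r_0$ is a free parameter. Under our hypothesis, compactness shows that there are no such neighborhoods when $r_0$ is small.

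We can now state the criterion on which the paper rests.

\begin{theorem}\label{crit}
Let $\Phi:U\to\R^m$ be radial or angular, and let $0<s\le n-1$. Let $\mu,\nu$ be $\gamma$-spread measures which give mass at most $Cr^s$ to every ball of radius $r$ and vanish on all $\lceil s\rceil$-planes. If
\begin{equation}\label{num}
\gamma+s>m+n-1,
\end{equation}
then for every Lebesgue null set $Z\subset\R^m$,
\[
(\mu\otimes\nu)\{(x,y):y-x\in U,\ \Phi(y-x)\in Z\}=0.
\]
\end{theorem}

We first reduce absolute continuity to a local statement. Fix a Schwartz function $\phi$ on $\R^m$ with $\hat\phi=1$ on $B(0,1)$ and $\hat\phi=0$ outside $B(0,2)$. Put $\phi_i(u)=8^{im}\phi(8^iu)$ and $\psi_i=\phi_i-\phi_{i-1}$.

\begin{lemma}\label{ac}
Let $\pi$ be a finite measure, $Y$ a measurable map into $\R^m$, and $(\mathcal P_i)$ a refining sequence of countable partitions. Let $D_i$ be the function equal to $\|(Y_*\pi_P)*\psi_i\|_1$ on each $P\in\mathcal P_i$ of positive mass. If $\sum_iD_i<\infty$ $\pi$-almost everywhere, then $Y_*\pi$ is absolutely continuous.
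\end{lemma}

\begin{proof}
Fix $M>0$. The set $G_i=\{D_1+\dots+D_i\le M\}$ is a union of elements of $\mathcal P_i$. The functions $f_i=Y_*(\pi|_{G_i})*\phi_i$ satisfy
\[
\|f_i-f_{i-1}\|_1\le\int_{G_i}D_i\,d\pi+\|\phi\|_1\,\pi(G_{i-1}\setminus G_i).
\]
The right side is summable, since $\sum_i1_{G_i}D_i\le M$. So $f_i$ converges in $L^1$. It also converges weakly to the image of $\pi$ restricted to $\bigcap_iG_i$, which therefore has a density. Let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
By a countable covering we may assume that $\mu$ and $\nu$ are carried by balls $S$ and $S'$ with $S'-S\subset U$, whose radii are small compared to their distance. Choose $\Lambda$ so that the $m$ singular values of $D\Phi$ lie in $[16/\Lambda,\Lambda/2]$ on $S'-S$.

For $\theta\in S^{n-1}$ let $W_\theta=\R\theta$ in the radial case and $W_\theta=\theta^\perp$ in the angular case. Let $P_\theta$ be the orthogonal projection onto $W_\theta$, and put $N(z)=T(z)/|T(z)|$. Then $D\Phi(z)^t$ has range $W_{N(z)}$. The vector $N(z)$ depends only on $z/|z|$, and $N$ is a bi-Lipschitz map of the sphere.

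By \eqref{num} we can fix $\sigma\in(\lceil s\rceil-1,s)$ and $\kappa\in(0,1)$ such that
\[
\chi:=\gamma-m-\kappa-(1+\kappa)(n-1-\sigma)>0.
\]
At step $i$ we write
\[
r=2^{-i},\qquad\ell=r^2,\qquad\delta=r^3,\qquad\rho=r^{1+\kappa}.
\]
Partition $\R^n$ into nested grid cubes of diameter $\ell$, and let $Q_i(x)$ be the cube containing $x$. We shall apply Lemma \ref{ac} to $\pi=\mu\otimes\nu$, the map $Y(x,y)=\Phi(y-x)$ and the partitions into products of two cubes.

\smallskip
{\it Step 1: most directions are good for a cube.}
Call $Q$ {\it heavy} if $\mu(Q)\ge i^{-2}/M_\mu(\ell)$. The other cubes have total mass $O(i^{-2})$. So, for $\mu$-almost every $x$, the cube $Q_i(x)$ is heavy for all large $i$. For a heavy cube put
\[
F_Q(\theta)=\ell^m\int_{W_\theta\cap\{1/(\Lambda\delta)\le|\xi|\le\Lambda/\delta\}}|\hat\mu_Q(\xi)|^4\,d\xi.
\]
By rotation invariance and scaling, the average over $\theta$ of Lebesgue measure on $W_\theta$ is a multiple of $|\xi|^{m-n}\lambda^n(d\xi)$. Take a smooth function $h$ supported in the unit ball, with $\hat h\ge0$ and with $\hat h\ge1$ on $B(0,\Lambda)$. Fourier inversion gives
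\begin{equation}\label{mean}
\begin{split}
\int_{S^{n-1}}F_Q(\theta)\,d\theta
&\le C\ell^m\delta^{n-m}\int_{\R^n}\hat h(\delta\xi)|\hat\mu_Q(\xi)|^4\,d\xi\\
&\le C\Bigl(\frac\ell\delta\Bigr)^m\frac{\mathcal E_\mu(\ell,\delta)}{\mu(Q)^4}\le Ci^8r^{\gamma-m}.
\end{split}
\end{equation}
Partition the sphere into Borel {\it caps} of diameter at most $C\rho$ and measure at least $C^{-1}\rho^{n-1}$. A cap is {\it bad for $Q$} if $F_Q>r^\kappa$ on at least a third of it. By \eqref{mean}, at most $Ci^8r^{\gamma-m-\kappa}\rho^{1-n}$ caps are bad for $Q$. We make the same definitions for $\nu$, writing $Q'$ for its cubes.

\smallskip
{\it Step 2: typical pairs avoid bad caps.}
Let $G$ be as in Theorem \ref{tubes}. For fixed $x\in S$, the points $y\in S'$ with $N(y-x)$ in a given cap lie in a $C\rho$-tube containing $x$. Hence the pairs $(x,y)\in G$ for which $Q_i(x)$ is heavy and $N(y-x)$ lies in a cap that is bad for $Q_i(x)$ have measure at most
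\[
CKi^8r^{\gamma-m-\kappa}\rho^{1-n+\sigma}=CKi^82^{-i\chi}.
\]
Apply the Borel--Cantelli lemma, let $\eps\to0$, and repeat with $\mu$ and $\nu$ exchanged. For almost every $(x,y)$ and all large $i$, the cubes $Q=Q_i(x)$ and $Q'=Q_i(y)$ are then heavy, and the cap containing $N(y-x)$ is bad for neither. This cap contains a direction $\theta$ with
\begin{equation}\label{good}
|\theta-N(y-x)|\le C\rho,\qquad F_Q(\theta)+F_{Q'}(\theta)\le2r^\kappa.
\end{equation}

\smallskip
{\it Step 3: linearization.}
Fix such $x,y,i,\theta$. Put $z=y-x$ and $J=D\Phi(z)P_\theta$. Since $D\Phi(z)=D\Phi(z)P_{N(z)}$ and $\ell\le\rho$, for $x'\in Q\cap S$ and $y'\in Q'\cap S'$ we have
\[
\Phi(y'-x')=\Phi(z)+J(y'-x'-z)+O(\ell\rho).
\]
Let $\omega$ be the image of $\mu_Q\otimes\nu_{Q'}$ under the affine map on the right. Because $\|\nabla\psi_i\|_1\le C/\delta$ and $\ell\rho/\delta=r^\kappa$,
\[
D_i(x,y)\le\|\omega*\psi_i\|_1+Cr^\kappa.
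\]
For large $i$ the map $J^t:\R^m\to W_\theta$ has singular values in $[8/\Lambda,\Lambda/2]$. The function $\hat\psi_i$ is bounded and supported in $\{1/(8\delta)\le|\zeta|\le2/\delta\}$, and
\[
|\hat\omega(\zeta)|^2=|\hat\mu_Q(J^t\zeta)|^2|\hat\nu_{Q'}(J^t\zeta)|^2\le|\hat\mu_Q(J^t\zeta)|^4+|\hat\nu_{Q'}(J^t\zeta)|^4.
\]
Plancherel's theorem and \eqref{good} give $\|\omega*\psi_i\|_2^2\le C\ell^{-m}r^\kappa$. Now $\omega$ is carried by a ball of radius $C\ell$, and $\int_{|u|>\ell}|\psi_i|\le Cr$. The Cauchy--Schwarz inequality yields $\|\omega*\psi_i\|_1\le Cr^{\kappa/2}$. Thus $D_i(x,y)\le C2^{-i\kappa/2}$ for all large $i$, and Lemma \ref{ac} applies.
\end{proof}

\section{Regular sets}

Here we apply Theorem \ref{crit} to the measure in \eqref{reg}. That measure is obviously $s$-spread, and for a radial map with $s=n/2$ this gives equality in \eqref{num}. Any gain in the exponent will therefore suffice.

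\begin{defi}
A closed set $A$ is {\it $(k,\beta)$-diffuse} if for every $x\in A$, every $0<r\le\diam A$ and every $k$-plane $P$, some point of $A\cap B(x,r)$ has distance at least $\beta r$ from $P$.
\end{defi}

\begin{theorem}\label{main}
For $n\ge2$, $C_0\ge1$ and $\beta>0$ there is $\eta>0$ such that the following holds for every $(s,C_0)$-regular set $A\subset\R^n$.
\begin{enumerate}
\item[(a)] Let $n/2-\eta<s\le n/2$. If $n$ is even, assume that $A$ is $(n/2,\beta)$-diffuse. Then $\lambda^1(\Delta(A))>0$. More generally, $\lambda^1(\varphi(A-A))>0$ for every curved gauge $\varphi$.
\item[(b)] Let $n-1-\eta<s\le n-1$ and assume that $A$ is $(n-1,\beta)$-diffuse. Then for every $E$ as in section 2 the set $\{l(y-x):x,y\in A,\ x\ne y\}$ has positive surface measure in $S_0$.
\end{enumerate}
\end{theorem}

The required gain is supplied by the next proposition. For a fixed non-integer dimension it is a theorem of Cladek and Tao \cite{CT}.

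\begin{prop}\label{energy}
Let $0<s_0\le n-1$ and $k=\lfloor s_0\rfloor$. There is $\eta_0=\eta_0(n,s_0,C_0,\beta)>0$ with the following property. If $s_0/2\le s\le s_0$ and $A$ is $(s,C_0)$-regular and $(k,\beta)$-diffuse, then the measure $\mu$ in \eqref{reg} is $(s+\eta_0)$-spread.
\end{prop}

\begin{proof}
We claim that there is $\eps\in(0,1)$, depending only on $n,s_0,C_0,\beta$, such that for all $x,y\in A$, $w\in\R^n$ and $r\le\diam A$ there are $x'\in A\cap B(x,r)$ and $y'\in A\cap B(y,r)$ with
\begin{equation}\label{hole}
\dist(x'+y'-w,A)\ge\eps r.
\end{equation}

We use the usual compactness of regular sets. Take a sequence of closed sets containing $0$, with diameters tending to infinity, which satisfy \eqref{reg} with exponents in $[s_0/2,s_0]$ and are $(k,\beta)$-diffuse. Along a subsequence the exponents converge and the measures converge vaguely. By the lower bound in \eqref{reg}, the sets converge locally to the support of the limit measure. This limit set satisfies \eqref{reg} and is $(k,\beta)$-diffuse, for all $r>0$.

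Suppose the claim fails with $\eps=j^{-2}$ for data $A^j,x_j,y_j,w_j,r_j$. Choose $z_j\in A^j$ within $r_j/j^2$ of $x_j+y_j-w_j$. Multiply the sets $A^j-x_j$, $A^j-y_j$ and $A^j-z_j$ by $j/r_j$ and pass to limits $A_1,A_2,A_3$. They contain $0$, are regular with a common exponent $s\le s_0$, and satisfy
\[
A_1+A_2\subset A_3.
\]
In particular $A_1\subset A_3$. The limit measures are comparable to $s$-dimensional Hausdorff measure on their supports. Hence $A_1$ has a point $a$ of density one for the measure on $A_3$.

Multiply $A_1-a$, $A_2$ and $A_3-a$ by common factors tending to infinity, and pass to limits $B_1,B_2,B_3$. A point of $B_3\setminus B_1$ would contradict the density property of $a$, by the lower bound in \eqref{reg}. So $B_3=B_1$, and
\[
B_1+B_2\subset B_1.
\]
Being diffuse, $B_2$ contains $k+1$ linearly independent vectors. Since $0\in B_1$, all their combinations with nonnegative integer coefficients lie in $B_1$. For large $R$ the set $B_1\cap B(0,R)$ thus contains at least $C^{-1}R^{k+1}$ uniformly separated points. This contradicts \eqref{reg}, because $s<k+1$. The claim follows.

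Now fix $w\in\R^n$, a ball $B$ of radius $\ell\le\diam A$, and $\delta\le\ell$. Give $A\times A$ the maximum metric. The function $g(x,y)=\dist(x+y-w,A)$ is $2$-Lipschitz. Put
\[
F=\{(x,y)\in(A\cap B)^2:g(x,y)\le\delta\},
\]
and let $v(r)$ be the $\mu\otimes\mu$-measure of the $r$-neighborhood of $F$.

Let $2\delta/\eps\le r\le\ell$, and take a maximal $5r$-separated subset of $F$, with $N$ points. By \eqref{hole}, each of them is within $r$ of a point whose distance from $F$ is at least $\eps r/4$. The balls of radius $\eps r/10$ about these new points are disjoint. Therefore
\[
v(2r)-v(\eps r/10)\ge NC_0^{-2}(\eps r/10)^{2s},\qquad v(2r)\le NC_0^2(7r)^{2s}.
\]
It follows that $v(\eps r/10)\le(1-c)v(2r)$ with $c=C_0^{-4}(\eps/70)^{2n}$. Iterating from $r=\ell$ we get
\[
(\mu\otimes\mu)(F)\le C\ell^{2s}(\delta/\ell)^{\eta_0},\qquad\eta_0=\frac{\log(1-c)}{\log(\eps/20)}.
\]
In the definition of $\mathcal E_\mu$, integrate first over $z_4$, then over $(z_1,z_2)$ with $w=z_3$, and finally over $z_3$. This gives $\mathcal E_\mu(\ell,\delta)\le C\delta^s\ell^{3s}(\delta/\ell)^{\eta_0}$. Since $M_\mu(\ell)\le C\ell^{-s}$, the proposition follows.
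\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Let $s_0=n/2$ and $k=\lfloor n/2\rfloor$, and require $\eta\le1/4$. If $n$ is odd, then $s\ge k+1/4$, and $A$ is automatically diffuse. Indeed, if $A\cap B(x,r)$ lies within $\beta'r$ of a $k$-plane, with $\beta'\le1$, then it is covered by $O(\beta'^{-k})$ balls of radius $\beta'r$. By \eqref{reg} this bounds $\beta'$ from below in terms of $n$ and $C_0$.

So Proposition \ref{energy} applies for every $n$, and $\mu$ is $\gamma$-spread with $\gamma=s+\eta_0$. Require also $\eta\le\eta_0/2$. Then $\gamma+s>n$ and $\gamma>k$. By Lemma \ref{planes}, $\mu$ vanishes on $k$-planes.

If $\mu$ vanishes on all $\lceil s\rceil$-planes, apply Theorem \ref{crit} with $\nu=\mu$ and $\Phi=\varphi$. Since $\mu$ has no atoms, the law of $\varphi(y-x)$ under $\mu\otimes\mu$ is absolutely continuous, and the assertion follows.

Otherwise $n$ is odd and $\mu(P)>0$ for some $(k+1)$-plane $P$. We then apply Theorem \ref{crit} to $\mu|_P$ in the space $P\cong\R^{k+1}$, with $k$ in place of $s$. Condition \eqref{num} becomes $\gamma>1$, which holds because $k\ge1$. The assertion follows again.

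(b) Take $s_0=k=n-1$ in Proposition \ref{energy}, and require $\eta\le\min(1/4,\eta_0/2)$. Then $\gamma=s+\eta_0$ satisfies $\gamma>n-1$ and $\gamma+s>2n-2$. Apply Lemma \ref{planes} and Theorem \ref{crit} to $l$ in the charts of $S_0$.
\end{proof}

\begin{cor}
Let $A\subset\R^n$ be a self-similar set of dimension $n/2$ with positive $n/2$-dimensional Hausdorff measure. Then $\lambda^1(\Delta(A))>0$.
\end{cor}

\begin{proof}
A self-similar set with positive Hausdorff measure in its dimension is regular \cite{FF}. So only even $n$ need be considered. If $A$ lies in an $n/2$-plane, it has positive Lebesgue measure there, and $\Delta(A)$ contains an interval by Steinhaus' theorem. Otherwise, by compactness, there is $c>0$ such that $A$ lies in the $c$-neighborhood of no $n/2$-plane. For $x\in A$ and $r\le\diam A$, the set $A\cap B(x,r)$ contains a similar copy of $A$ of diameter comparable to $r$. Hence $A$ is diffuse and Theorem \ref{main} applies.
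\end{proof}

\begin{remark}
Regularity cannot be omitted in part (a). As in \cite{Fal}, intersect the $q_i^{-2}/\log q_i$-neighborhoods of $q_i^{-1}\mathbb Z^n\cap[0,1]^n$, for rapidly increasing integers $q_i$. The result has dimension $n/2$. Its distance set is null, since the $i$th lattice determines $O(q_i^2)$ distances. For even $n$, we do not know whether diffuseness can be omitted when $s=n/2$.
\end{remark}

\begin{remark}
For $E=I$, part (b) concerns the set of directions determined by $A$. This set is known to have positive measure when the dimension exceeds $n-1$ \cite{IMS}, and a piece of a hyperplane shows that the endpoint needs a further hypothesis. It is essential that both $x$ and $y$ vary. The planar four-corner Cantor set satisfies the hypotheses of (b), but its radial projection from every fixed point is null \cite{SS}.
\end{remark}

\section{Critical operator scaling fields}

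We now turn to random fields. Throughout, $\{X(x)\}_{x\in\R^d}$ is stochastically continuous and satisfies \eqref{os} with $H=a_p$. We fix a jointly measurable version. Replacing $E$ by $E/H$, we assume $H=a_p=1$. The coordinates $(\tau,l)$ and the ellipsoid $S_0$ refer to $E$ on $\R^d$.

Write $\R^d=W\oplus V$, where $V$ is the spectral subspace of the eigenvalues with real part $a_p$, and $W$ that of the others. Let $\lambda_V$ be Lebesgue measure on $V$. Put
\[
\Box g(u_0,u_1,u_2)=g(u_0+u_1+u_2)-g(u_0+u_1)-g(u_0+u_2)+g(u_0),
\]
and let $\LL$ be the event that $\Box X=0$ almost everywhere on $V^3$. By Fubini's theorem and stochastic continuity, $\LL$ agrees up to a null event with the event that $X$ is additive on a given countable dense subgroup of $V$. So $\LL$ is the event that $X$ is linear on $V$.

\begin{theorem}\label{field}
For Lebesgue almost every $x\in\R^d$, the measure $\PP(X(x)\in\cdot\,;\ \LL^c)$ is absolutely continuous.
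\end{theorem}

We shall show that, off $\LL$, the graph of $X$ splits into spread pieces. This needs some notation. By \eqref{quasi}, $(V,\tau,\lambda_V)$ is a space of homogeneous type. Christ's theorem \cite[Theorem 11]{Ch} gives $b\in(0,1)$ and nested partitions $\mathcal D_j$ of $V$, up to null sets, such that every $I\in\mathcal D_j$ lies between two concentric $\tau$-balls of radii $C^{-1}b^j$ and $Cb^j$. The sets $w+I$ with $w\in W$ and $I\in\mathcal D_j$ will be called {\it cells of generation $j$}. Each carries a uniform distribution, and $I_j(t)$ denotes the cell containing $t$.

By \eqref{quasi} there are $N_0\ge1$ and $c_0>0$ with the following property. Every cell $I$ of generation $j$ has a subcell $I^*$ of generation $j+N_0$, of relative measure at least $c_0$, such that
\begin{equation}\label{core}
I^*+u_0+u_1+u_2\subset I\quad\text{for all $u_0,u_1,u_2\in V$ with $\tau(u_k)\le b^{j+N_0}$.}
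\end{equation}
It suffices to take a subcell next to the center. We make the same choice for all $w$.

Let $\lambda'=\lambda^d+\lambda_V$, and let $L^0$ be the Polish space of Borel functions on $\R^d$ with local convergence in $\lambda'$-measure. The law in $L^0$ of a measurable field is determined by its finite-dimensional distributions. So by \eqref{os}, for each $t$, the magnifications
\[
X_{t,j}(u)=b^{-j}\bigl(X(t+b^{jE}u)-X(t)\bigr),\qquad j\in\mathbb Z,
\]
form a stationary sequence in $L^0$. For $g\in L^0$ let $\varrho_\kappa(g)$ be the probability that $|\Box g|>\kappa$ at three independent uniform points of the unit $\tau$-ball of $V$. Put
\[
e_K(g)=\lambda'\{u:\tau(u)\le R,\ |g(u)|>K\},
\]
where $R$ is a large constant depending only on $E$ and the partitions.

\begin{lemma}\label{erg}
\begin{enumerate}
\item[(a)] For each $t$, the event $\LL_t$ that $\Box X_{t,0}=0$ almost everywhere on $V^3$ agrees with $\LL$ up to a null event.
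\item[(b)] Almost surely on $\LL^c$, the following holds for almost every $t$. For all positive rational $\kappa,K,\eps_0$, the sets
\[
\{j\ge0:\varrho_\kappa(X_{t,j})\ge\kappa\}\quad\text{and}\quad\{j\ge0:e_K(X_{t,j})\le\eps_0\}
\]
have asymptotic densities. These tend to one as $\kappa\to0$ and as $K\to\infty$, respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The $L^0$-valued process $t\mapsto X_{t,0}$ is continuous in probability and has constant law. By Lusin's theorem, every real Borel function of it is continuous in probability. Hence $\PP(\LL_t\triangle\LL)\to0$ as $t\to0$. By scaling, this probability is unchanged when $t$ is replaced by $c^Et$. So it is zero.

(b) Fix $t$. The events $\{\varrho_0(X_{t,j})=0\}$, $j\in\mathbb Z$, increase with $j$, have equal probabilities, and have intersection $\LL_t$. Thus almost surely on $\LL^c$ we have $\varrho_0(X_{t,j})>0$ for all $j$.

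By Birkhoff's theorem, the density of visits of the sequence to a Borel subset of $L^0$ is a conditional probability given the invariant $\sigma$-field. It is therefore almost surely continuous along any given increasing sequence of sets. The sets $\{\varrho_\kappa\ge\kappa\}$ increase to $\{\varrho_0>0\}$, and the sets $\{e_K\le\eps_0\}$ increase to $L^0$. Fubini's theorem finishes the proof.
\end{proof}

\begin{prop}\label{graph}
Almost surely on $\LL^c$, almost all of $\R^d$ is covered by countably many Borel sets $G$ with the following property. The image $\mu^G$ of $\lambda^d|_G$ under $t\mapsto(t,X(t))$ has compact support and is $\gamma$-spread for some $\gamma>d$.
\end{prop}

\begin{proof}
Fix a path $f$ for which Lemma \ref{erg}(b) holds. In this proof $\mathbf P$ and $\mathbf E$ refer only to auxiliary uniform points. Given $\kappa$, call $j$ {\it rough for $t$} if
\[
t\in I_j(t)^*\quad\text{and}\quad\varrho_\kappa(X_{t,j+N_0})\ge\kappa.
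\]

\smallskip
{\it Step 1: one rough scale.}
There is $\beta=\beta(\kappa)\in(0,1)$ with the following property. Let $I,I'$ be cells of generation $j$, and suppose that $j$ is rough for some $t\in I$. Let $t_1,t_2$ be independent and uniform in $I,I'$. Then for all Borel functions $g_1,g_2$,
\begin{equation}\label{rough}
\mathbf P\bigl(|f(t_1)+g_1(t_2)+g_2(t_1+t_2)|>\beta b^j\bigr)\ge\beta.
\end{equation}

To see this, take $u_0,u_1,u_2$ uniform in $\{u\in V:\tau(u)\le b^{j+N_0}\}$ and $y$ uniform in $(I')^*$, all independent. Put $a=t+u_0$ and consider the four pairs
\[
(a+u_1+u_2,\,y-u_1),\quad(a+u_1,\,y-u_1),\quad(a+u_2,\,y),\quad(a,\,y).
\]
By \eqref{core} each lies in $I\times I'$. Conditioning on $u_1,u_2$ shows that each has density at most $C$ with respect to the law of $(t_1,t_2)$. Evaluate the function in \eqref{rough} at these pairs and add with signs $+,-,-,+$. The terms in $g_1$ and $g_2$ cancel, leaving $\Box f(a,u_1,u_2)$. This exceeds $\kappa b^{j+N_0}$ in modulus with probability at least $\kappa$. So \eqref{rough} holds with $\beta=\frac\kappa4\min(b^{N_0},C^{-1})$.

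\smallskip
{\it Step 2: the sets $G$.}
Fix a rational $\eps_0>0$ which is small in terms of $\beta$ and the geometric constants above. Given $K\ge1$, call $j$ {\it tame for $t$} if $e_K(X_{t,j})\le\eps_0$. Let $\eps>0$ be a small number depending on $\kappa$ and $K$, to be specified in Step 4.

Let $G=G(\kappa,K,i_0)$ consist of the $t$ with $|t|+|f(t)|\le i_0$ such that for all $i\ge i_0$:
\begin{enumerate}
\item[(i)] at least $c_0i/2$ integers in $[2i,3i)$ are rough for $t$;
\item[(ii)] at most $c_0\beta i/64$ integers in $[2i,3i]$ are not tame for $t$;
\item[(iii)] more than half of the integers in $[(1-\eps)i,i]$ are tame for $t$.
\end{enumerate}
The event $\{t\in I_j(t)^*\}$ is determined by generation $j+N_0$ and has conditional probability at least $c_0$ given generation $j$. Apply the strong law for bounded martingale differences along each residue class modulo $N_0$. For almost every $t$, the event then occurs for at least $c_0i-o(i)$ integers $j\in[2i,3i)$. By Lemma \ref{erg}(b), choosing first $\kappa$, then $K$ and then $i_0$, almost every $t$ belongs to one of these countably many sets. Fix one of them.

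\smallskip
{\it Step 3: many rough scales.}
Let $i\ge i_0$ and $h\in\R^d$. Let $t_1,t_2,t_3$ be independent and uniform in three given cells of generation $2i$. Put
\[
t_4=t_1+t_2-t_3-h,\qquad Y=f(t_1)+f(t_2)-f(t_3)-f(t_4).
\]
We show that for some $\eta_1=\eta_1(\kappa,K)>0$,
\begin{equation}\label{decay}
\mathbf P\bigl(t_1,\dots,t_4\in G,\ |Y|\le b^{3i}\bigr)\le Cb^{\eta_1i}.
\end{equation}

For $j\ge2i$ let $\mathcal F_j$ be generated by $I_j(t_1),I_j(t_2),I_j(t_3)$, and put
\[
S_j=\bigl\{\mathbf P(|Y|>5Kb^j\mid\mathcal F_j)\le\beta/2\bigr\}.
\]
Suppose that $|Y|\le b^j$ and that $j$ is tame for all four points. Then $S_j$ occurs. Indeed, resample $t_1,t_2,t_3$ in their cells of generation $j$, obtaining $t_1',\dots,t_4'$. Each vector $b^{-jE}(t_k'-t_k)$ lies in $V\cap\{\tau\le R\}$ if $R$ is large, and has density at most $C$ with respect to $\lambda_V$. So outside an event of probability $4C\eps_0\le\beta/2$, all four differences $|f(t_k')-f(t_k)|$ are at most $Kb^j$.

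Choose an integer $N\ge1$ with $5Kb^N\le\beta$. Let $R_j\in\mathcal F_j$ be the event that $j$ is rough for some point of $I_j(t_1)$. Conditioning on $t_3$ and using \eqref{rough}, we get on $R_j$
\[
\beta\le\mathbf P(|Y|>5Kb^{j+N}\mid\mathcal F_j)\le\beta/2+\mathbf P(S_{j+N}^c\mid\mathcal F_j).
\]
Since $e^{\beta/4}(1-(1-e^{-1})\beta/2)\le1$, the $\mathcal F_{j+N}$-measurable variables
\[
Z_j=\exp\bigl(\tfrac\beta4\,1_{R_j}-1_{S_{j+N}^c}\bigr)
\]
satisfy $\mathbf E(Z_j\mid\mathcal F_j)\le1$. Their product along a residue class modulo $N$ thus has mean at most one. By H\"older's inequality,
\[
\mathbf E\prod_{j=2i}^{3i-N}Z_j^{1/N}\le1.
\]
On the event in \eqref{decay}, properties (i) and (ii) give
\[
\sum_{j=2i}^{3i-N}\log Z_j\ge\frac\beta4\Bigl(\frac{c_0i}2-N\Bigr)-4\cdot\frac{c_0\beta i}{64}=\frac{c_0\beta i}{16}-\frac{\beta N}4.
\]
Markov's inequality proves \eqref{decay}, with $b^{\eta_1}=\exp(-c_0\beta/(16N))$.

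\smallskip
{\it Step 4: return to Euclidean balls.}
Let $r$ be small, $\ell=r^2$, $\delta=r^3$, and $b^{i+1}<r\le b^i$. By \eqref{growth} applied on $V$, cells of generation $2i$ have Euclidean diameter at most $C\ell^{1-\eps}$. So the cells meeting a ball of radius $\ell$ in $\R^d$ fill a volume of at most $C\ell^{d(1-\eps)}$. Integrating \eqref{decay} over triples of such cells and over $|h|\le\delta$ gives
\[
\mathcal E_{\mu^G}(\ell,\delta)\le C\delta^d\ell^{3d(1-\eps)}r^{\eta_1}.
\]

Next let $t,t'\in G$ satisfy $b^{i'+1}<\tau(t-t')\le b^{i'}$ with $i'\ge i_0$. By (iii), some $j\in[(1-\eps)i',i']$ is tame for both. For large $R$, the $\tau$-ball of radius $b^j$ about $t$ in $\R^d$ lies within $\tau$-distance $Rb^j$ of both points. If $2\eps_0<\lambda^d\{\tau\le1\}$, it contains a point at which $f$ is within $Kb^j$ of both $f(t)$ and $f(t')$. By \eqref{growth} and $a_p=1$,
\[
|f(t)-f(t')|\le C\tau(t-t')^{1-\eps}\le C|t-t'|^{1-2\eps}.
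\]
Hence $M_{\mu^G}(\ell)\le C\ell^{-d-2\eps}$, and
\[
M_{\mu^G}(r^2)^4\,\mathcal E_{\mu^G}(r^2,r^3)\le Cr^{d+\eta_1-(16+6d)\eps}.
\]
The number $\eta_1$ does not depend on $\eps$. Taking $\eps=\min(\eta_1,1)/(32+12d)$ makes the exponent larger than $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{field}]
On $U=\{(x,w)\in\R^d\times\R:x\ne0\}$ consider
\[
\Phi(x,w)=\bigl(l(x),\,w/\tau(x)\bigr)\in S_0\times\R.
\]
This submersion is constant along the orbits of $r^{E\oplus1}$, so it is angular in each chart. Let $Z\subset S_0\times\R$ be a Borel null set.

The measures $\mu^G$ give mass at most $Cr^d$ to balls of radius $r$, and they vanish on hyperplanes by Lemma \ref{planes}. So Theorem \ref{crit} applies to any two of them, with $n=d+1$ and $m=s=d$. It follows that almost surely on $\LL^c$,
\[
\Phi\bigl(x,X(t+x)-X(t)\bigr)\notin Z\quad\text{for almost every }(t,x).
\]

Put $\pi_\theta=\PP(X(\theta)\in\cdot\,;\ \LL^c)$ for $\theta\in S_0$. By \eqref{os} and Lemma \ref{erg}(a), the law of $(X(t+x)-X(t))/\tau(x)$ restricted to $\LL^c$ is $\pi_{l(x)}$. Take expectations and integrate in polar coordinates. This shows that the measure $\pi_\theta(dw)\,d\theta$ vanishes on $Z$.

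That measure therefore has a density on $S_0\times\R$. By uniqueness of disintegration, $\pi_\theta$ is absolutely continuous for almost every $\theta$. Scaling gives the assertion for almost every $x$.
\end{proof}

\begin{cor}
Let $\{X(t)\}_{t\in\R}$ be $1$-self-similar with stationary increments. Then for every Borel set $Z\subset\R$ of Lebesgue measure zero,
\[
\PP(X(1)\in Z)=\PP\bigl(X(1)\in Z\text{ and }X(t)=tX(1)\text{ for all }t\in\mathbb Q\bigr).
\]
\end{cor}

\begin{proof}
Stochastic continuity follows from \eqref{os} when $d=1$. The event $\LL$ is the event that $X$ is additive on $\mathbb Q$. By scaling, the conclusion of Theorem \ref{field} passes from one $x>0$ to $x=1$.
\end{proof}

\begin{remark}
Both exceptions in Theorem \ref{field} are needed. The process $X(t)=t\xi$ is critical for any random variable $\xi$. If $Y$ is a Cauchy process, then $X(x_1,x_2)=Y(x_1)$ is a critical field with $\PP(\LL)=0$ which vanishes on a line.
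\end{remark}

\begin{remark}
The stable fields of \cite{BMS} require $H<a_1$, but critical fields exist for every $E$. Let $q=\operatorname{trace}E$. Take any point process $\{(y_i,r_i)\}$ with intensity $r^{-q-1}dy\,dr$ whose law is invariant under the maps $(y,r)\mapsto(c^Ey+h,cr)$. As in the one-dimensional constructions of \cite{Ver}, put
\[
X(x)=\sum_ir_i^H\bigl(1_{\{\tau(x-y_i)\le r_i\}}-1_{\{\tau(y_i)\le r_i\}}\bigr).
\]
The sum converges and is stochastically continuous, because the integral $\int_0^\infty\min(r^H,1)\min(|r^{-E}x|,1)\,dr/r$ is finite and tends to zero with $x$. It satisfies \eqref{os} for every $H>0$. For $H=a_p$, Theorem \ref{field} applies without any independence assumption on the points.
\end{remark}

\end{document}
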